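# Flatness of group von Neumann algebras and the coexact spectral gap of amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lück proved that for an amenable group $\Gamma$ the higher Tor-modules of the von Neumann algebra $\mathcal N(\Gamma)$ over $\mathbb C\Gamma$ have dimension zero. We determine when they vanish: $\mathcal N(\Gamma)$ is flat over $\mathbb C\Gamma$ if and only if $\Gamma$ is locally virtually cyclic. This proves Lück's flatness conjecture. The main step is that $H_1(\Gamma;\mathcal N(\Gamma))\neq0$ for every finitely generated amenable group that is not virtually cyclic. This also proves a conjecture of Hua, Lin, Wang and Zhang on coexact spectral gaps. Finally, we show that $G_0(\mathbb C\Gamma)=0$ for every non-amenable group.

## 1. Introduction

We regard $\mathcal N(\Gamma)$ and $\ell^2\Gamma$ as right $\mathbb C\Gamma$-modules. For a right module $V$ we write $H_p(\Gamma;V)=\operatorname{Tor}_p^{\mathbb C\Gamma}(V,\mathbb C)$. Homology and cohomology are always unreduced. Finite groups count as virtually cyclic. A group is *locally virtually cyclic* if all its finitely generated subgroups are virtually cyclic.

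### Previous results

Using his dimension function and ideas of Cheeger and Gromov [CG], Lück proved [L1, Theorem 5.1] that for amenable $\Gamma$ and every $\mathbb C\Gamma$-module $M$,
$$\dim_{\mathcal N(\Gamma)}\operatorname{Tor}^{\mathbb C\Gamma}_p(\mathcal N(\Gamma),M)=0\qquad(p\ge1).\tag{1.1}$$
Kropholler and Lorensen [KL] showed that (1.1) characterizes amenability. They used the following result, due to Bartholdi [Ba] for fields.

**Embedding theorem** ([Ba], [KL, Theorem A]). *If $\Gamma$ is non-amenable and $k$ is a domain, then for some $n\ge 1$ there is an injective homomorphism of left $k\Gamma$-modules $(k\Gamma)^{n+1}\to(k\Gamma)^n$.*

Three problems related to (1.1) have, to our knowledge, remained open.

*Flatness.* Lück asked when the modules in (1.1) are actually zero [L1, Remark 5.15]. He showed that they vanish for locally virtually cyclic groups, and that subgroups $\mathbb Z^2$ and $\mathbb Z*\mathbb Z$ are obstructions. He conjectured that flatness holds only for locally virtually cyclic groups [L2, Conjecture 6.49]. Mattox [Ma] proved this for a class of elementary amenable groups.

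*The coexact gap.* A finitely presented group has a *coexact spectral gap* if the boundary map $\partial_2$ on the $\ell^2$-chains of its Cayley 2-complex has closed range. Dubashinskiy [D, Theorem 1.5] proved that such a group is virtually cyclic or has exponential growth. Hua, Lin, Wang and Zhang [HLWZ] proved that there is no gap for $BS(1,m)$ with $m\ge2$, nor for amenable groups with first Betti number at least two. They conjectured that an amenable group with a gap is virtually cyclic [HLWZ, Conjecture 1.4].

*The Grothendieck group.* Let $G_0(\mathbb C\Gamma)$ be the Grothendieck group of all finitely generated $\mathbb C\Gamma$-modules. Lück deduced from (1.1) that $[\mathbb C\Gamma]$ has infinite order if $\Gamma$ is amenable. He showed that $[\mathbb C\Gamma]=0$ if $\Gamma\supset\mathbb Z*\mathbb Z$, and suggested that this class detects amenability [L1, §6]. The possibility that $G_0(\mathbb C\Gamma)=0$ for all non-amenable groups is raised in [LR, §3.1.2].

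### New results

We settle all three problems.

**Theorem A.** *For any group $\Gamma$ the following are equivalent.*

1. *$\mathcal N(\Gamma)$ is flat over $\mathbb C\Gamma$.*
2. *$\ell^2\Gamma$ is flat over $\mathbb C\Gamma$.*
3. *$\Gamma$ is locally virtually cyclic.*

For finitely generated amenable groups, a single Tor-module decides the question.

**Theorem B.** *For a finitely generated amenable group $\Gamma$ the following are equivalent.*

1. *$\Gamma$ is virtually cyclic.*
2. *$H_1(\Gamma;\mathcal N(\Gamma))=0$.*
3. *$H_1(\Gamma;\ell^2\Gamma)=0$.*
4. *$H^2(\Gamma;\ell^2\Gamma)=0$.*

*If $\Gamma$ is finitely presented, these conditions are also equivalent to the following.*

5. *$\Gamma$ has a coexact spectral gap.*

**Theorem C.** *If $\Gamma$ is non-amenable and $k$ is a domain, then $G_0(k\Gamma)=0$. Consequently, $\Gamma$ is amenable if and only if $G_0(\mathbb C\Gamma)\ne0$, if and only if $[\mathbb C\Gamma]\neq0$.*

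### Method

Most of the work is in Theorem B. In §2 we express the vanishing of $H_1$ as an operator inequality (G). In §3 we use (G) to extend an almost harmonic cocycle to a multiplicative cocycle with values in a tensor algebra, with uniform bounds. If the original cocycle points in enough directions, the logarithm of the norm of the extension is Lipschitz and uniformly strictly subharmonic. No such function exists on an amenable group. In §4 we deduce that an infinite amenable group satisfying (G) virtually maps onto $\mathbb Z$. In §5 we show that the kernel is finite.

Several tools are borrowed. The tensor series in §3 are modelled on the Magnus expansion and Chen's iterated integrals, and the majorant argument on Kodaira–Nirenberg–Spencer deformation theory. In §4, harmonic cocycles are obtained as limits as in [Mo, KS, LP]. The averaging of covariance operators follows [O, EO], and the passage to a virtual homomorphism onto $\mathbb Z$ follows [S]. Conjugation by exponential weights in §5 is the method of Combes and Thomas [CT].

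## 2. The gap condition

In §§2–5 the group $\Gamma$ is finitely generated. It acts on functions by $(gf)(x)=f(g^{-1}x)$. We realize $\mathcal N=\mathcal N(\Gamma)$ as the algebra of bounded operators on $\ell^2\Gamma$ that commute with right translations. Thus $\mathbb C\Gamma\subset\mathcal N$. Evaluation at the basis vector $e$ embeds $\mathcal N$ in $\ell^2\Gamma$ as a right $\mathbb C\Gamma$-module. We write $\operatorname{tr}$ for the standard unnormalized trace on matrices over $\mathcal N$.

Let $\langle S\mid\mathcal R\rangle$ be a presentation with $S$ finite and $\mathcal R$ countable. Let $d$ be the column $(s-1)_{s\in S}$ over $\mathbb C\Gamma$. For $r\in\mathcal R$ let $\delta_r$ be the row of Fox derivatives $(\partial r/\partial s)_{s\in S}$. For finite $R\subset\mathcal R$ let $\delta_R$ be the matrix with rows $\delta_r$, $r\in R$. Then $\delta_Rd=0$. The chain complex of the Cayley 2-complex gives
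$$H_1(\Gamma;V)=\{x\in V^{1\times S}:xd=0\}\Big/\bigcup_{R\text{ finite}}V^{1\times R}\,\delta_R .\tag{2.1}$$

Acting on columns, these matrices define bounded operators
$$\ell^2\Gamma\xrightarrow{\ d\ }(\ell^2\Gamma)^S\xrightarrow{\ \delta_R\ }(\ell^2\Gamma)^R .$$
Let $Q$ be the orthogonal projection onto $\overline{\operatorname{im}d}$. Let $P=1-Q$, the projection onto $\ker d^*$. Both are matrices over $\mathcal N$, and $\delta_RQ=0$. Consider the following condition.

> **(G)** There are a finite set $R\subset \mathcal R$ and a constant $C>0$ such that $\|P\omega\|\le C\|\delta_R\omega\|$ for all $\omega\in(\ell^2\Gamma)^S$.

**Lemma 2.1.** *Each of the conditions $H_1(\Gamma;\mathcal N)=0$ and $H_1(\Gamma;\ell^2\Gamma)=0$ is equivalent to* (G). *In particular,* (G) *is independent of the presentation. It passes to subgroups of finite index.*

*Proof.* Condition (G) holds if and only if $P=A\delta_R$ for some finite $R$ and some matrix $A$ over $\mathcal N$. Indeed, given (G), define $A(\delta_R\omega)=P\omega$, extend by continuity, and put $A=0$ on $(\operatorname{im}\delta_R)^\perp$. This operator commutes with right translations. The converse is clear.

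Since $Pd=0$, the rows of $P$ are cycles in (2.1). If $H_1(\Gamma;\mathcal N)=0$, they are boundaries, so $P=A\delta_R$ for some $R$ and $A$. Conversely, suppose $P=A\delta_R$. If $x\in\mathcal N^{1\times S}$ and $xd=0$, then $xQ=0$. Hence $x=xP=(xA)\delta_R$ is a boundary.

Applying the involution $f^*(g)=\overline{f(g^{-1})}$ to (2.1), we see that $H_1(\Gamma;\ell^2\Gamma)=0$ means
$$\ker d^*=\bigcup_R\operatorname{im}\delta_R^* .$$
This follows from (G), because $P=\delta_R^*A^*$. Conversely, suppose the equality holds. The union is countable, so by the Baire and open mapping theorems $\operatorname{im}\delta_R^*=\ker d^*$ for some $R$. Then $\delta_R$ is bounded below on $\ker d^*$, which gives (G).

Finally, if $\Gamma_0$ has finite index, then $\ell^2\Gamma\cong\ell^2\Gamma_0\otimes_{\mathbb C\Gamma_0}\mathbb C\Gamma$. Shapiro's lemma gives $H_1(\Gamma;\ell^2\Gamma)\cong H_1(\Gamma_0;\ell^2\Gamma_0)$. ∎

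A *symmetric system* is a finite nonempty set $S$ with an involution $s\mapsto\bar s$ and a map $S\to\Gamma$, such that the image generates $\Gamma$ and $\bar s$ represents the inverse of $s$. The map need not be injective, and we omit it from the notation. We write $\mathbf E_s$ for the average over $s\in S$.

For a symmetric system we take $\mathcal R$ to consist of all positive words $r=s_1\cdots s_l$ representing $e$. These include the words $s\bar s$, so they present $\Gamma$. For such a word,
$$\delta_r\omega=\sum_{j=1}^l s_1\cdots s_{j-1}\,\omega(s_j).\tag{2.2}$$

## 3. A criterion for non-amenability

**Proposition 3.1.** *Let $\Gamma$ satisfy* (G), *and let $S$ be a symmetric system. Suppose that for every $\varepsilon>0$ there is $\xi\in\ell^2\Gamma$ such that the vectors $b(s)=s\xi-\xi$ satisfy*
$$\mathbf E_s\|b(s)\|^2=1,\qquad\|\mathbf E_sb(s)\|\le\varepsilon,\qquad\mathbf E_s\mathbf E_t|\langle b(s),b(t)\rangle|^2\le\frac1{36}.\tag{3.1}$$
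*Then $\Gamma$ is non-amenable.*

Fix $R\neq\emptyset$ and $C$ as in (G). Put $\mathcal H_0=\mathbb C$ and $\mathcal H_k=(\ell^2\Gamma)^{\otimes k}=\ell^2(\Gamma^k)$, and let
$$\mathcal T=\prod_{k\ge0}\mathcal H_k .$$
This is an algebra of formal series, with multiplication given by the tensor product. Every series with constant term $1$ is invertible. The diagonal action of $\Gamma$ is by algebra automorphisms and is isometric in each degree.

For $k\ge1$ the $\Gamma$-set $\Gamma^k$ is free, so $\mathcal H_k$ is an orthogonal sum of copies of $\ell^2\Gamma$. Hence $d,\delta_R,P,Q$ are defined with $\mathcal H_k$ in place of $\ell^2\Gamma$. Moreover, (G) holds on $\mathcal H_k^S$ **with the same constant $C$ for every $k$**.

**Lemma 3.2.** *There is $\tau_0\in(0,1]$, depending only on $S,R,C$, with the following property. Let $0<\varepsilon\le1$ and $\xi\in\ell^2\Gamma$. Put $b(g)=g\xi-\xi$, and assume $\mathbf E_s\|b(s)\|^2=1$. Then there is a map $c=\sum_kc_k\colon\Gamma\to\mathcal T$, with $c_k(g)\in\mathcal H_k$, such that*

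(i) *$c(gg')=c(g)\cdot g\,c(g')$ for all $g,g'$, and $c_0=1$, $c_1=b$;*

(ii) *$\sum_{k\ge1}\tau_0^k\|c_k(s)\|\le1$ for all $s\in S$;*

(iii) *$\|2\,\mathbf E_sc_2(s)-\mathbf E_s\,b(s)\otimes b(s)\|\le\varepsilon$.*

*Proof.* We choose a formal series $u=1+u_1+u_2+\cdots$ with $u_1=\xi$, and put $c(g)=u^{-1}\cdot gu$. Then (i) holds for every choice of $u_2,u_3,\dots$. The equation $u\cdot c(g)=gu$ gives
$$c_k(g)=gu_k-u_k-\sum_{j=1}^{k-1}u_j\otimes c_{k-j}(g).$$
Thus $\omega_k=(c_k(s))_{s\in S}$ is the sum of $du_k$ and a vector depending only on $u_1,\dots,u_{k-1}$. Since $\operatorname{im}d$ is dense in $\operatorname{im}Q$, we can choose the $u_k$ successively so that
$$\|Q\omega_k\|\le2^{-k}\varepsilon\qquad(k\ge2).\tag{3.2}$$
No bound on the $u_k$ themselves will be needed.

Put $a_k=\max_s\|c_k(s)\|$. Then $a_0=1$ and $a_1\le\sqrt{|S|}$. Let $L\ge2$ bound the lengths of the words in $R$. For $r=s_1\cdots s_l\in R$, property (i) gives
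$$1=c(s_1)\cdot s_1c(s_2)\cdots(s_1\cdots s_{l-1})c(s_l).$$
Take the part of degree $k\ge2$. By (2.2), the terms in which a single factor has degree $k$ sum to $\delta_r\omega_k$. Therefore
$$\|\delta_r\omega_k\|\le B_k:=\sum_{\substack{k_1+\dots+k_L=k\\0\le k_j<k}}a_{k_1}\cdots a_{k_L}.$$
With $C_1=C\sqrt{|R|}$, condition (G) and (3.2) give
$$a_k\le\|\omega_k\|\le2^{-k}+C_1B_k\qquad(k\ge2).\tag{3.3}$$

Put $C_2=\sqrt{|S|}+1$. Choose $\tau_0>0$ with $2C_2\tau_0\le1$ and $2^{L+2}C_1C_2\tau_0\le1$. We claim that
$$y_n:=\sum_{k=1}^na_k\tau_0^k\le2C_2\tau_0\qquad\text{for all }n.$$
This is clear for $n=1$. Suppose it holds for $n$, so that $y_n\le1$. Each tuple occurring in $B_2,\dots,B_{n+1}$ has all entries at most $n$ and at least two nonzero entries. Hence (3.3) yields
$$y_{n+1}\le C_2\tau_0+C_1\big((1+y_n)^L-1-Ly_n\big)\le C_2\tau_0+2^LC_1y_n^2\le2C_2\tau_0 .$$
This proves the claim and hence (ii).

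For (iii), take degrees one and two in the identity $1=c(\bar s)\cdot s^{-1}c(s)$. We obtain
$$s^{-1}b(s)=-b(\bar s),\qquad s^{-1}c_2(s)=b(\bar s)\otimes b(\bar s)-c_2(\bar s).$$
Consequently
$$d^*\omega_2=\sum_s(s^{-1}-1)c_2(s)=|S|\big(\mathbf E_s\,b(s)\otimes b(s)-2\,\mathbf E_sc_2(s)\big).$$
Since $d^*=d^*Q$ and $\|d^*\|\le2\sqrt{|S|}$, (iii) follows from (3.2). ∎

*Proof of Proposition 3.1.* For $v=\sum_k v_k\in\mathcal T$ put $\|v\|^2=\sum_k\|v_k\|^2$. The series of finite norm form the Hilbert space $\bigoplus_k\mathcal H_k$. For such a series $v$ and a homogeneous element $x$,
$$\|vx\|=\|v\|\,\|x\|.\tag{3.4}$$

Let $0<\tau\le\tau_0/2$ and $0<\varepsilon\le1$; both are specified below. Take $\xi$ as in (3.1) and $c$ as in Lemma 3.2, and put
$$c^\tau(g)=\sum_k\tau^kc_k(g).$$
This map still satisfies the cocycle identity in (i). By (ii) and (3.4), $\|c^\tau(gs)\|\le2\|c^\tau(g)\|$. Thus all these norms are finite. They are at least $1$, because the constant term is $1$. Define
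$$\psi(g)=\log\|c^\tau(g)\|^2 .$$
By the symmetry of $S$,
$$|\psi(gs)-\psi(g)|\le\log4\qquad(g\in\Gamma,\ s\in S).\tag{3.5}$$

Fix $g$, and let $v$ be the unit vector $g^{-1}c^\tau(g)/\|c^\tau(g)\|$. The cocycle identity gives
$$\psi(gs)-\psi(g)=\log\|v\,c^\tau(s)\|^2 .$$
By (ii) and (3.4), we have $\|c_k(s)\|\le\tau_0^{-k}$ and $\|vc^\tau(s)-v\|\le1/2$, and also
$$\big\|vc^\tau(s)-v-\tau\,vb(s)-\tau^2\,vc_2(s)\big\|\le(\tau/\tau_0)^3 .$$
Put $\alpha_s=\operatorname{Re}\langle vb(s),v\rangle$. Expanding the squared norm and then the logarithm gives
$$\psi(gs)-\psi(g)\ \ge\ 2\tau\alpha_s+\tau^2\Big(\|b(s)\|^2+2\operatorname{Re}\langle vc_2(s),v\rangle-2\alpha_s^2\Big)-C_3\tau^3 .\tag{3.6}$$
Here $C_3$ depends only on $\tau_0$. In particular it is independent of $g$, $\tau$, $\varepsilon$ and $\xi$.

We now average (3.6) over $s$. By (3.4), the linear functional $x\mapsto\langle vx,v\rangle$ has norm at most $1$ on each $\mathcal H_k$. This gives three estimates.

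* First, $|\mathbf E_s\alpha_s|\le\|\mathbf E_sb(s)\|\le\varepsilon$.

* Second, $\|\mathbf E_s\,b(s)\otimes b(s)\|^2=\mathbf E_s\mathbf E_t\langle b(s),b(t)\rangle^2\le1/36$. By (iii),
$$\big|\mathbf E_s\,2\operatorname{Re}\langle vc_2(s),v\rangle\big|\le\tfrac16+\varepsilon .$$

* Third, on $\mathcal H_1$ the functional equals $\langle\,\cdot\,,w\rangle$ for some $w$ with $\|w\|\le1$. Let $T=\mathbf E_s\langle\,\cdot\,,b(s)\rangle b(s)$. Its squared Hilbert–Schmidt norm is $\mathbf E_s\mathbf E_t|\langle b(s),b(t)\rangle|^2$. Thus
$$\mathbf E_s\alpha_s^2\le\langle Tw,w\rangle\le\|T\|_{\rm HS}\le\tfrac16 .$$

Since $\mathbf E_s\|b(s)\|^2=1$ and $\tau\le1$, it follows that
$$\mathbf E_s\big(\psi(gs)-\psi(g)\big)\ge\tfrac12\tau^2-3\tau\varepsilon-C_3\tau^3 .$$
Choose $\tau$ so that $C_3\tau\le1/8$, and then take $\varepsilon=\tau/24$. We obtain
$$\mathbf E_s\big(\psi(gs)-\psi(g)\big)\ge\tau^2/4\qquad\text{for every }g\in\Gamma.\tag{3.7}$$

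Sum (3.7) over a finite set $F\subset\Gamma$. The terms with $gs\in F$ cancel under the involution $(g,s)\mapsto(gs,\bar s)$. By (3.5),
$$\tfrac14\tau^2\,|S|\,|F|\le(\log4)\cdot\#\{(g,s)\in F\times S:gs\notin F\}.$$
Hence $\Gamma$ fails Følner's condition. ∎

## 4. Finding a homomorphism to $\mathbb Z$

**Proposition 4.1.** *If $\Gamma$ is infinite, amenable and satisfies* (G), *then a subgroup of finite index maps onto $\mathbb Z$.*

*Proof.* Choose a symmetric system $S$ in which some letter represents $e$. The operator $\Delta=d^*d$ on $\ell^2\Gamma$ has $0$ in its spectrum, because $\Gamma$ is amenable. It is injective, because $\Gamma$ is infinite. Choose a nonzero vector $\xi_n$ in its spectral subspace for $[0,1/n]$, scaled so that $\|d\xi_n\|^2=|S|$.

Put $b_n(g)=g\xi_n-\xi_n$. Then $\mathbf E_s\|b_n(s)\|^2=1$. Also $\mathbf E_sb_n(s)\to0$, since
$$\Delta\xi_n=-2|S|\,\mathbf E_sb_n(s),\qquad\|\Delta\xi_n\|^2\le\tfrac1n\langle\Delta\xi_n,\xi_n\rangle=|S|/n .$$

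For each $g$ the sequence $(b_n(g))_n$ is bounded, by the cocycle identity. Fix a free ultrafilter on $\mathbb N$, and let $(\pi,\mathcal K)$ be the corresponding Hilbert space ultrapower of the regular representation. The $b_n$ define a map $b\colon\Gamma\to\mathcal K$ with
$$b(gg')=b(g)+\pi(g)b(g'),\qquad\mathbf E_sb(s)=0,\qquad\mathbf E_s\|b(s)\|^2=1 .$$

The set $S^m$ of words of length $m$ is again a symmetric system, with involution $s_1\cdots s_m\mapsto\bar s_m\cdots\bar s_1$. Put
$$T_m=\mathbf E_{w\in S^m}\langle\,\cdot\,,b(w)\rangle b(w),\qquad\Phi(T)=\mathbf E_s\,\pi(s)T\pi(s)^{-1}.$$
From $b(sw)=b(s)+\pi(s)b(w)$ we get inductively that $\mathbf E_{w\in S^m}b(w)=0$ and $T_{m+1}=T_1+\Phi(T_m)$. Hence
$$T_m=\sum_{j=0}^{m-1}\Phi^j(T_1),\qquad\operatorname{Tr}T_m=m,$$
where $\operatorname{Tr}$ is the ordinary operator trace.

The map $\Phi$ is an average of unitaries on the Hilbert space of Hilbert–Schmidt operators. By the mean ergodic theorem, $T_m/m$ converges in Hilbert–Schmidt norm to a positive operator $T_\infty$ fixed by $\Phi$. By strict convexity, $T_\infty$ is fixed by each of these unitaries. So it commutes with $\pi(\Gamma)$.

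Suppose $T_\infty=0$. Fix $m$ with $\|T_m\|_{\rm HS}<m/6$. Along the ultrafilter, with $w,w'$ ranging over $S^m$, we have
$$\mathbf E_w\|b_n(w)\|^2\to m,\qquad\|\mathbf E_wb_n(w)\|\to0,$$
$$\mathbf E_w\mathbf E_{w'}|\langle b_n(w),b_n(w')\rangle|^2\to\|T_m\|_{\rm HS}^2<m^2/36 .$$
So for every $\varepsilon>0$, a scalar multiple of some $\xi_n$ satisfies (3.1) for the fixed system $S^m$. Condition (G) holds for this system by Lemma 2.1. Proposition 3.1 then contradicts amenability.

Thus $T_\infty\ne0$. Being compact and positive, it has a finite-dimensional eigenspace $W$ with positive eigenvalue. The orthogonal projection $p$ onto $W$ commutes with $\pi(\Gamma)$. Therefore $\operatorname{Tr}(pT_m)=m\operatorname{Tr}(pT_1)$, and so $\operatorname{Tr}(pT_1)=\operatorname{Tr}(pT_\infty)>0$. It follows that
$$\mathbf E_{w\in S^m}\|pb(w)\|^2=\operatorname{Tr}(pT_m)\longrightarrow\infty .$$
The affine action $x\mapsto\pi(g)x+pb(g)$ on $W$ therefore has an unbounded orbit.

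The image of $\Gamma$ in the affine group of $W$ is an infinite, finitely generated, amenable linear group. By the Tits alternative [T], a finitely generated linear group without non-abelian free subgroups is virtually solvable. Take a solvable subgroup of finite index in the image, and then the last term of its derived series that still has finite index. This term is finitely generated and has infinite abelianization, so it maps onto $\mathbb Z$. Its preimage in $\Gamma$ is the required subgroup. ∎

## 5. The kernel of a homomorphism to $\mathbb Z$

**Proposition 5.1.** *Let $\Gamma$ satisfy* (G), *and let $h\colon\Gamma\to\mathbb Z$ be a surjective homomorphism with infinite kernel $K$. Then $K$ is non-amenable.*

*Proof.* For $z\in\mathbb C$, let $M_z$ be multiplication by $e^{zh}$ on arbitrary functions on $\Gamma$, and on tuples of such functions. For a matrix $a$ over $\mathbb C\Gamma$, let $a_z$ be obtained by replacing each $g$ by $e^{zh(g)}g$. On arbitrary functions,
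$$a_z=M_z\,a\,M_{-z}.$$
As a family of bounded operators between $\ell^2$-spaces, $a_z$ is holomorphic in $z$.

*Step 1: analytic continuation of $Q$.* Put $D=\delta_R^*\delta_R$. By (G), $\ker D=\operatorname{im}Q$ and $\operatorname{spec}D\subset\{0\}\cup[C^{-2},\infty)$. For $z$ in a small disc $|z|<\rho$, the Riesz idempotent
$$Q_z=\frac1{2\pi i}\oint_{|\zeta|=C^{-2}/2}(\zeta-D_z)^{-1}\,d\zeta$$
is defined. It is a matrix over $\mathcal N$, depends holomorphically on $z$, and satisfies $Q_0=Q$.

For imaginary $z$ the operator $M_z$ is unitary, so $Q_z=M_zQM_{-z}$. For such $z$ we therefore have
$$Q_zd_z=d_z,\qquad Q_z\big((s,x),(s',y)\big)=e^{z(h(x)-h(y))}\,Q\big((s,x),(s',y)\big).\tag{5.1}$$
The second formula refers to matrix coefficients in the standard basis of $\ell^2(S\times\Gamma)$. By the identity theorem, (5.1) holds throughout the disc.

*Step 2: $\operatorname{im}Q_z=\operatorname{im}d_z$ for real $z$ with $0<|z|<\rho$.* Since $\Gamma$ is infinite, $d$ is injective, so $\operatorname{tr}Q=1$. The diagonal coefficients in (5.1) give $\operatorname{tr}Q_z=1$. The range of an idempotent matrix over $\mathcal N$ has von Neumann dimension equal to its trace. Hence $\operatorname{im}Q_z$ has dimension $1$.

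Choose $s\in S$ with $h(s)\ne0$. Then
$$\|d_zf\|\ge\|e^{zh(s)}sf-f\|\ge|e^{zh(s)}-1|\,\|f\| .$$
So $\operatorname{im}d_z$ is closed and has dimension $1$. It lies in $\operatorname{im}Q_z$ by (5.1). Faithfulness of the dimension gives equality.

Fix $0<\eta<\rho$, and let $z=\pm\eta$. Let $\omega\in(\ell^2\Gamma)^S$ be finitely supported. By (5.1) and the equality just proved,
$$M_zQ\omega=Q_zM_z\omega=d_zf'$$
for some $f'\in\ell^2\Gamma$ with $\|f'\|\le C_4\|M_z\omega\|$. The constant $C_4$ is independent of $\omega$ and of the sign of $z$. Setting $f=M_{-z}f'$, we obtain a function on $\Gamma$ with
$$df=Q\omega,\qquad\|M_zf\|\le C_4\|M_z\omega\| .\tag{5.2}$$

*Step 3: a weighted Poincaré inequality.* Put $w=e^{-\eta|h|}$. We claim that
$$\|wf\|\le2C_4\|w\,df\|\qquad\text{whenever }wf\in\ell^2\Gamma.\tag{5.3}$$
The operator $d$ is bounded for the weighted norms. By density, we may therefore assume that $f$ is finitely supported.

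Write $df=\omega_++\omega_-$, where $\omega_+$ is supported on $\{h\ge0\}$ and $\omega_-$ on $\{h<0\}$. Then $\|M_{\mp\eta}\omega_\pm\|\le\|w\,df\|$. Apply (5.2) to $\omega_\pm$ with $z=\mp\eta$. Since $w\le e^{\mp\eta h}$ everywhere, we get functions $f_\pm$ with
$$df_\pm=Q\omega_\pm,\qquad\|wf_\pm\|\le C_4\|w\,df\| .$$
Now $d(f-f_+-f_-)=df-Q\,df=0$, so $f-f_+-f_-$ is constant. Its product with $w$ is square summable, and $w=1$ on the infinite set $K$. The constant is therefore zero, and (5.3) follows.

*Step 4: conclusion.* Choose $t\in\Gamma$ with $h(t)=1$. Given a unit vector $\varphi\in\ell^2K$, define $f(t^ny)=\varphi(y)$ for $n\in\mathbb Z$ and $y\in K$. Then $1\le\|wf\|<\infty$. With $k_{s,n}=t^{-n}s\,t^{n-h(s)}\in K$, we have
$$(sf-f)(t^ny)=(k_{s,n}\varphi-\varphi)(y).$$
Thus (5.3) gives
$$1\le4C_4^2\sum_{s\in S}\sum_{n\in\mathbb Z}e^{-2\eta|n|}\,\|k_{s,n}\varphi-\varphi\|^2 .$$
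If the countable group $K$ were amenable, there would be unit vectors $\varphi_j$ with $\|k\varphi_j-\varphi_j\|\to0$ for every $k\in K$. The right side would then tend to $0$ by dominated convergence, a contradiction. ∎

## 6. Proofs of Theorems A and B

We first prove the easy direction, which for $\mathcal N(\Gamma)$ is in [L1, Remark 5.15].

**Lemma 6.1.** *If $\Gamma$ is locally virtually cyclic, then $\mathcal N(\Gamma)$ and $\ell^2\Gamma$ are flat over $\mathbb C\Gamma$.*

*Proof.* Let $V$ be either module, and let $M$ be a left $\mathbb C\Gamma$-module. For a subgroup $H$ we have $\operatorname{Tor}_1^{\mathbb CH}(V,M)=H_1(H;V\otimes_{\mathbb C}M)$, with the diagonal action.

This group vanishes if $H$ is trivial. If $H\cong\mathbb Z$, then $\ell^2\Gamma$ is a Hilbert sum of copies of $\ell^2\mathbb Z\cong L^2(S^1)$. A nonzero Laurent polynomial has finitely many zeros, so $V\subset\ell^2\Gamma$ is torsion-free over the principal ideal domain $\mathbb CH$. It is therefore flat over $\mathbb CH$.

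By transfer, $H_1(H;V\otimes M)=0$ for every virtually cyclic $H$. Homology commutes with directed unions of groups, so $H_1(\Gamma;V\otimes M)=0$. ∎

*Proof of Theorem B.* By Lemma 2.1, conditions (2) and (3) are each equivalent to (G). By Lemma 6.1, (1) implies both.

Suppose (G) holds and $\Gamma$ is infinite. By Proposition 4.1, a subgroup $\Gamma_0$ of finite index maps onto $\mathbb Z$. By Lemma 2.1, $\Gamma_0$ satisfies (G). The kernel of $\Gamma_0\to\mathbb Z$ is amenable, so it is finite by Proposition 5.1. Hence $\Gamma$ is virtually cyclic. This proves the equivalence of (1), (2) and (3).

For (4) and (5) we use the following consequence of (1.1), valid for any presentation as in §2:
$$\bigcap_{r\in\mathcal R}\ker\delta_r=\operatorname{im}Q .\tag{6.1}$$
To prove it, let $\Pi$ be the projection onto $\ker d^*\cap\bigcap_r\ker\delta_r$. This is a matrix over $\mathcal N$ with $\Pi d=0$ and $\delta_r\Pi=0$ for all $r$. By (2.1), the map $x\mapsto x\Pi$ induces a surjection from $H_1(\Gamma;\mathcal N)$ onto $\mathcal N^{1\times S}\Pi$. The target is a projective module of dimension $\operatorname{tr}\Pi$. By (1.1), $\operatorname{tr}\Pi=0$. So $\Pi=0$, which is (6.1).

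Assume (4). Extend the chain complex of the Cayley 2-complex to a free resolution of $\mathbb C$. The 2-cocycles with values in $\ell^2\Gamma$ form a closed subspace $Z^2$ of the Fréchet space $\prod_{r\in\mathcal R}\ell^2\Gamma$. By (4) and (6.1), the map
$$\operatorname{im}P\to Z^2,\qquad\omega\mapsto(\delta_r\omega)_r,$$
is a continuous bijection. Its inverse is continuous by the open mapping theorem, and so is bounded in terms of finitely many coordinates. This is (G). Conversely, (1) implies (4) by transfer to a trivial or infinite cyclic subgroup of finite index.

Finally, let $\mathcal R$ be finite. The involution identifies $\partial_2$ with $\delta_{\mathcal R}^*$, so (5) says that $\delta_{\mathcal R}$ has closed range. By (6.1), this holds if and only if $\delta_{\mathcal R}$ is bounded below on $\operatorname{im}P$. This is again (G). ∎

*Proof of Theorem A.* Lemma 6.1 shows that (3) implies (1) and (2). For the converse, let $V(\Gamma)$ denote either $\mathcal N(\Gamma)$ or $\ell^2\Gamma$, and suppose it is flat.

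We first show that $\Gamma$ is amenable, following [KL]. Otherwise the embedding theorem gives an $(n+1)\times n$ matrix $a$ over $\mathbb C\Gamma$ such that $x\mapsto xa$ is injective on rows over $\mathbb C\Gamma$. By flatness it is injective on rows over $V(\Gamma)$. However, $a\colon(\ell^2\Gamma)^n\to(\ell^2\Gamma)^{n+1}$ cannot have dense range, by von Neumann dimension. The projection $p$ onto $(\operatorname{im}a)^\perp$ is then a nonzero matrix over $\mathcal N(\Gamma)\subset V(\Gamma)$ with $pa=0$. This is a contradiction.

Now let $H\le\Gamma$ be finitely generated. The right $\mathbb CH$-module $V(H)$ is a direct summand of $V(\Gamma)$. A retraction is given by the conditional expectation in the case of $\mathcal N$, and by restriction of functions in the case of $\ell^2$. Hence $H_1(H;V(H))$ is a direct summand of
$$H_1(H;V(\Gamma))\cong\operatorname{Tor}_1^{\mathbb C\Gamma}\big(V(\Gamma),\mathbb C[\Gamma/H]\big)=0 .$$
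Since $H$ is amenable, Theorem B shows that it is virtually cyclic. ∎

The proof also exhibits the failure of flatness explicitly. If $\Gamma$ is amenable and $H$ is a finitely generated subgroup that is not virtually cyclic, then $\operatorname{Tor}_1^{\mathbb C\Gamma}(\mathcal N(\Gamma),\mathbb C[\Gamma/H])$ is a nonzero module of dimension zero.

## 7. Proof of Theorem C

We combine the embedding theorem with an Eilenberg swindle. Put $\Lambda=k\Gamma$, and take an embedding $\Lambda^{n+1}\to\Lambda^n$. Adding free summands and composing, we obtain embeddings $\Lambda^{2m}\to\Lambda^m$ for all $m\ge n$. Fix such an $m$, put $F=\Lambda^m$, and let $\phi\colon F\oplus F\to F$ be injective. Then $[\operatorname{coker}\phi]=-[F]$ in $G_0(\Lambda)$.

For arbitrary submodules $A,B\subset F$ there is an exact sequence of finitely generated modules
$$0\to F/A\oplus F/B\to F/\phi(A\oplus B)\to\operatorname{coker}\phi\to0 .$$
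Therefore
$$[F/\phi(A\oplus B)]=[F/A]+[F/B]-[F].\tag{7.1}$$

Given $A$, define $B_0=0$ and $B_{j+1}=\phi(A\oplus B_j)$. This sequence is increasing, and its union $B$ satisfies $\phi(A\oplus B)=B$. So (7.1) gives $[F/A]=[F]$ for every submodule $A$. Taking $A=F$ shows that $[F]=0$, and hence $[F/A]=0$ for every $A$.

Every finitely generated module is a quotient of $\Lambda^m$ for some $m\ge n$. Thus $G_0(\Lambda)=0$. The last assertion of Theorem C follows because $[\mathbb C\Gamma]$ has infinite order when $\Gamma$ is amenable [L1, §6]. ∎
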